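\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\lis}{\mathrm{lisse}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\BMS}{\mathrm{BMS}}
\newcommand{\TC}{\mathrm{TC}}
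\newcommand{\MS}{\mathrm{MS}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\HZ}{\mathrm H\Z}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title[Projective-line stabilization and motivic cohomology]
{Projective-line stabilization and the motivic cohomology of singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every quasi-compact quasi-separated scheme we prove that the
motivic cohomology of Elmanto--Morrow and Bouis is the projective-line
stabilization of the left Kan extension of Bloch's cycle complexes.
The motivic spectra that represent it are therefore stable under
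arbitrary base change, with integral coefficients. This settles the
comparison with the theory of Annala, Hoyois, and Iwasa proposed by
Elmanto and Morrow. The proof uses a criterion for blow-up excision
in terms of square scaling on the projective line. For Zariski sheaves
of spectra, the criterion shows that the bundle formula for \(\Pp^1\)
implies the formula for all projective bundles. We also prove that
inverting the projective line in pointed Zariski or Nisnevich sheaves
gives a stable category with elementary blow-up excision. Both
conditions can thus be removed from the definition of motivic spectra.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The algebraic \(K\)-theory of singular schemes can be built from that
of smooth schemes in two steps. Left Kan extension from smooth
\(\Z\)-algebras gives connective \(K\)-theory. The Bass construction
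then supplies the negative \(K\)-groups. The first step applied to
Bloch's cycle complexes gives the lisse motivic complexes
\(\Z(q)^\lis\). On local rings these lie in degrees at most \(q\), so
they cannot account for negative \(K\)-groups. Elmanto and Morrow over
fields, and Bouis in general, construct complexes \(\Z(q)^\mot\) that
do. Their construction uses topological cyclic homology and the cdh
topology. For example, \(\Z(0)^\mot(X)=\RG_\cdh(X,\Z)\), while the
sheafified lisse complex of weight zero is \(\RG_\Nis(X,\Z)\).
\cite[Appendix~A]{EHKSY} \cite[\S6]{TT} \cite{EM,BouisI}

All schemes below are quasi-compact and quasi-separated (qcqs).
We write \(\MS_S\) for the category of motivic spectra of Annala,
Hoyois, and Iwasa, in which the affine line is not contracted, and
\(T\) for the projective line pointed at infinity. Definitions are
collected in Section~\ref{sec:definitions}.

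\subsection{Motivic cohomology and base change}

\subsubsection{The comparison problem}

The category \(\MS_S\) offers another way to correct the lisse
complexes. One forces them to satisfy Nisnevich descent, elementary
blow-up excision, and the projective bundle formula. This amounts to
pulling the classical motivic cohomology spectrum back from \(\MS_\Z\)
to \(\MS_S\). Elmanto and Morrow record the hope that the result agrees
with their theory over a field, and with that of Bouis on all qcqs
schemes. Bouis shows that the complexes \(\Z(q)^\mot\) define an object
\(\HZ^\mot_S\) of \(\MS_S\). The problem is then whether these objects
are compatible with pullback.
\cite[\S1.6.2]{EM} \cite[Corollary~4.20]{BouisII}

With rational coefficients, Annala, Hoyois, and Iwasa obtain base
change from the Adams decomposition of \(K\)-theory. After
\(\A^1\)-localization, the comparison is given by the work of
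Bachmann, Elmanto, and Morrow and of Bouis. Burghardt studies the
\(\A^1\)-invariance of motivic spectra with finite coefficients, which
bears on the primes invertible on the base. On Noetherian schemes
there is also a different universal description of \(\Z(q)^\mot\), as
the pro-cdh sheafification of \(\Z(q)^\lis\).
\cite[\S9]{AHIdual} \cite{BEM} \cite[Theorem~6.5]{BouisI}
\cite{Burghardt,KS} \cite[Corollary~C]{BouisII}

\medskip
\noindent\textbf{Base change (Theorem~\ref{thm:base-change}).}
For every morphism \(f:S'\to S\) of qcqs schemes, the canonical map
\[
 f^*\HZ^\mot_S\longrightarrow\HZ^\mot_{S'}
\]
is an equivalence in \(\MS_{S'}\). The two theories of motivic
cohomology therefore agree. No prime is inverted, and the schemes may
be singular, nonreduced, or of mixed characteristic.

\subsubsection{An explicit formula}

We deduce base change from a more precise statement, which is a motivic
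form of the Bass construction.

\medskip
\noindent\textbf{Delooping formula (Theorem~\ref{thm:delooping}).}
For every qcqs \(X\) and all integers \(j,q\),
\[
 H^j_\mot(X,\Z(q))\cong
 \colim_k H^{j+2k}_\Nis\bigl(X_+\wedge T^{\wedge k},\Z(q+k)^\lis\bigr).
\]
The transition maps are exterior products with \(c_1(\OO(1))\).
The right side involves only cycle complexes on smooth schemes, left
Kan extension, and Nisnevich cohomology. Modulo a prime, the difference
between lisse and syntomic cohomology is rigid, in the sense that its
value on a henselian local ring depends only on the residue field.
Theorem~\ref{thm:rigid} shows that the displayed colimit turns every
rigid module into a cdh sheaf. This accounts for the cdh topology in
the definition of \(\Z(q)^\mot\).

\subsection{The projective line and blow-ups}

\subsubsection{Square scaling}

The colimit above involves only products of projective lines. Our proof
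of cdh descent needs its value on \(\Pp^n\). Annala and Iwasa derive
the bundle formula for \(\Pp^n\) from the formula for \(\Pp^1\)
together with elementary blow-up excision. In applications the latter
has been verified by a separate argument.
\cite[Lemma~3.3.5]{AI} \cite[\S4.3]{BouisII}

We remove this hypothesis by a method of Chen. He observes that
\(z\mapsto a^2z\) acts trivially on the logarithmic motive of
\(\Pp^1\). Using this and a nilpotence argument, he glues families of
classes obtained by scaling over the two charts of a parameter line.
He then compares their values at \(0\) and \(1\). In his setting the
triviality of square scaling is a consequence of blow-up invariance.
We use the method to prove an implication in the other direction.
\cite[Lemma~2.8 and Propositions~3.5 and~12.4]{Chen}

\medskip
\noindent\textbf{Excision criterion (Theorem~\ref{thm:criterion}).}
Let \(E\) be a Zariski sheaf of spectra on smooth \(S\)-schemes.
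Suppose that on every group \(\pi_jE(\Pp^1_X)\) the restrictions to
\(0\) and \(1\) agree and square scalings act trivially. Then \(E\)
satisfies elementary blow-up excision. As a consequence, the bundle
formula for \(\Pp^1\) implies the projective bundle formula in every
rank (Corollary~\ref{cor:bundle}). Chen proves the corresponding
statement for sheaves invariant under the projection from \(\Pp^1\)
\cite[Theorem~9.1]{Chen}.

\subsubsection{A presentation of motivic spectra}

Annala and Iwasa first defined motivic spectra by inverting \(T\) in
pointed Zariski sheaves of spaces. They point out that this category
may fail to be stable, and they introduce the subcategory of
fundamental objects for that reason. The category \(\MS_S\) is defined
by imposing stability and elementary blow-up excision in addition.
\cite[Introduction and Theorem~2.4.5]{AI} \cite[Corollary~4.13]{AHI}

\medskip
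\noindent\textbf{Presentation (Theorem~\ref{thm:presentation}).}
The canonical functor
\[
 \Shv_\Nis(\Sm/S)_*[T^{-1}]\longrightarrow\MS_S
\]
is an equivalence, and the same holds for the Zariski topology. Thus
the original category of Annala and Iwasa is stable, and all its
objects are fundamental. Smooth blow-up excision and the Atiyah duality
theorem of \cite{AHIdual} follow from Nisnevich descent and the
invertibility of \(T\) alone.

\medskip
Section~\ref{sec:definitions} lists the inputs and states the results
on motivic cohomology. Section~\ref{sec:scaling} proves the excision
criterion, and Section~\ref{sec:inversion} deduces the presentation.
Section~\ref{sec:rigid} proves cdh descent for rigid modules.
Section~\ref{sec:comparison} completes the comparison. The last two
sections use Section~\ref{sec:scaling} and are independent of
Section~\ref{sec:inversion}.

\section{Sheaves, spectra, and statements on motivic cohomology}
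\label{sec:definitions}

\subsection{Sheaves and motivic spectra}

Let \(\Sm/S\) be the category of smooth finitely presented
\(S\)-schemes. Unmarked products of schemes are over \(\Z\). We write
\(M(X)\) for the sheaf of spectra \(\Sigma^\infty_+X\). If \(E\) is a
sheaf of spectra and \(Y\) is a pointed presheaf or a sheaf of spectra,
then \(E(Y)\) is the mapping spectrum and \(E^Y\) is the internal
mapping object. We put \(E^*(Y)=\pi_{-*}E(Y)\). A presheaf on qcqs
schemes is \emph{finitary} if it takes cofiltered limits with affine
transition maps to colimits.

Zariski, Nisnevich, and cdh descent are equivalent to vanishing on the
empty scheme and excision for the usual distinguished squares
\cite{Voevodsky}. Colimits of such sheaves of spectra are therefore
computed on sections. On a Noetherian scheme of finite dimension the
Nisnevich topos is hypercomplete, so equivalences and truncatedness can
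be tested on henselian stalks.

For \(n\geq1\), let \(L=\{(l,v)\in\Pp^{n-1}\times\A^n:v\in l\}\) be the
blow-up of \(\A^n\) at the origin. A Zariski sheaf on \(\Sm/S\)
satisfies \emph{elementary blow-up excision} if, for all \(n\) and all
\(X\in\Sm/S\), it sends the product of \(X\) with
\begin{equation}\label{eq:square}
\begin{matrix}
 \Pp^{n-1}&\longrightarrow&L\\
 \downarrow&&\downarrow\\
 \{0\}&\longrightarrow&\A^n
\end{matrix}
\end{equation}
to a cartesian square. For \(\tau=\Zar,\Nis\), the category
\(\MS^\tau_S\) is obtained from the \(\tau\)-sheaves of spectra with
this property by making \(T\) tensor-invertible. We write
\(\MS_S=\MS_S^\Nis\) \cite{AHI,AHIdual}.

We use the following model of the inversion \cite[\S1.3]{AI}. A
\emph{lax \(T\)-spectrum} is a symmetric sequence \((E_q)_{q\geq0}\) of
Nisnevich sheaves of spectra that is a module over the free commutative
algebra on \(T\) placed in degree one. It has a natural map
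\(\sigma:E\to RE\), where \((RE)_q=E_{q+1}^T\). The category \(\MS_S\)
is the reflective subcategory where \(\sigma\) is an equivalence and
each \(E_q\) satisfies elementary blow-up excision. Pushforward is
computed levelwise. Pullback is levelwise pullback followed by the
reflection.

\subsection{Motivic cohomology and its lisse version}\label{sec:inputs}

Put \(H_q=\Z(q)^\mot[2q]\), with \(\Z(q)^\mot\) as in \cite{BouisI}.
Over a field this is the complex of \cite{EM}. On smooth
\(\Z\)-schemes it is the classical motivic complex
\cite[Theorem~A]{BK}. Let \(A_q\) be the Nisnevich sheafification of
the left Kan extension of \(H_q|_{\Sm/\Z}\) to qcqs schemes. Thus
\[
 A_q(X)=\RG_\Nis(X,\Z(q)^\lis)[2q].
\]
This sheaf is finitary, because Nisnevich squares descend along
Noetherian approximations. Its value on a henselian local ring \(R\) is
\(\Z(q)^\lis(R)[2q]\). There is a map \(A_q\to H_q\), which is an
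equivalence on smooth \(\Z\)-schemes.

The following known properties are all that we need about \(H\).
\begin{enumerate}
\item[(M1)] \emph{Products.} The \(H_q\) are finitary Nisnevich
 sheaves, zero for \(q<0\). They form a graded commutative algebra
 \(H\), the associated graded of a multiplicative filtration on
 \(K\)-theory \cite[Theorem~C]{BouisI}.
\item[(M2)] \emph{Chern classes.} There is a pointed map
 \(c_1:\Pic\to\Omega^\infty H_1\) from the Picard stack that
 identifies the Picard group of \(X\) with \(\pi_0H_1(X)\). The
 projective bundle formula holds for \(H\)
 \cite[Example~2.15 and Theorem~4.19]{BouisII}. Vector bundles
 therefore have Chern classes satisfying the Whitney formula
 \cite[\S4]{AI}.
\item[(M3)] \emph{The defining square.} The algebra \(H\) is the
 pullback of a diagram of graded commutative algebras
 \[
  L_\cdh A\longrightarrow L_\cdh H^\TC\longleftarrow H^\TC .
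 \]
 In particular, \(\cofib(H\to H^\TC)\) is a cdh sheaf, and \(A\to H\)
 is an equivalence after cdh sheafification. For a prime \(p\), one has
 \(H^\TC_q/p=\F_p(q)^\BMS[2q]\), the syntomic complex of the \(p\)-adic
 completion. It is finitary and zero for \(q<0\)
 \cite[Definitions~1.2--1.3 and Theorem~B]{BouisI}.
\item[(M4)] \emph{Low degrees.} For a local ring \(R\), the natural
 maps induce equivalences
 \[
  \Q(q)^\lis(R)\simeq\tau^{\leq2q}\Q(q)^\mot(R),\qquad
  \F_p(q)^\lis(R)\simeq\tau^{\leq q}\F_p(q)^\mot(R)
 \]
 \cite[Corollary~2.3, Lemma~2.9, and Corollary~2.12]{BouisII}.
\item[(M5)] \emph{Rigidity.} The map \(\F_p(q)^\mot\to\F_p(q)^\BMS\)
 factors through the syntomic complex \(\F_p(q)^\syn\) of Bhatt and
 Lurie. The map \(\F_p(q)^\mot\to\F_p(q)^\syn\) is an isomorphism in
 degrees at most \(q\) \cite[\S5 and Theorem~5.10]{BouisI}. The fiber
 of \(\F_p(q)^\syn\to\F_p(q)^\BMS\) is
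 \(\RG_\et(-,j_!\mu_p^{\otimes q})\), where \(j\) is the inclusion of
 the locus where \(p\) is invertible \cite[Remark~8.4.4]{BL}. This
 fiber and \(\tau^{>q}\F_p(q)^\syn\) both send henselian surjections of
 rings to equivalences \cite{Gabber} \cite[Theorem~5.2]{AMMM}
 \cite[proof of Proposition~2.7]{BouisII}.
\end{enumerate}

Left Kan extension from \(\Sm/\Z\) and sheafification are symmetric
monoidal. Hence \(A\to H\) is a map of graded commutative algebras.
The map \(c_1\) lifts to \(A_1\), since the sheaf \(\Pic=B\Gm\) is a
colimit of smooth \(\Z\)-schemes. Put
\[
 h=c_1(\OO(1))\in\pi_0A_1(T).
\]
Every graded \(A\)-module \(N\) restricts to a symmetric sequence of
sheaves on \(\Sm/S\), and \(h\) makes this sequence a lax
\(T\)-spectrum \(N_S\). The commutative algebra \(H_S\) lies in
\(\MS_S\) \cite[Corollary~4.20]{BouisII}. This is the object
\(\HZ_S^\mot\) of the introduction.

\subsection{Telescopes}

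For a graded \(A\)-module \(N\), write \(N\langle k\rangle_q=N_{q+k}\)
and \(T^k=T^{\wedge k}\). We identify \(\pi_*N_q(X_+\wedge T^k)\) with
the summand of \(\pi_*N_q(X\times(\Pp^1)^k)\) consisting of the classes
that vanish when any one coordinate is set to infinity. Define
\[
 \Tel N=\colim_k N^{T^k}\langle k\rangle,\qquad
 (\Tel N)_q(X)=\colim_kN_{q+k}(X_+\wedge T^k).
\]
The transition map sends \(x\) to \(x\times h\), with \(h\) in a new
last coordinate. This is an exact, colimit-preserving endofunctor of
graded \(A\)-modules. It preserves every excision property that is
stable under product with \(\Pp^1\).

We say that \(N\) satisfies the \emph{\(\Pp^1\)-bundle formula} if
\(N\to N^T\langle1\rangle\) is an equivalence. In that case
\(N\simeq\Tel N\). At the other extreme, the definition gives
\begin{equation}\label{eq:nilpotent}
 \Tel N=0\quad\Longleftrightarrow\quad
 \text{each }x\in\pi_*N_q(X)\text{ has }x\times h^{\times m}=0
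 \text{ for }m\gg0.
\end{equation}
Here \(X\) and \(q\) are arbitrary. The right side says that
\(N\to\Tel N\) is zero on homotopy groups.

\begin{theorem}[Delooping formula]\label{thm:delooping}
For every qcqs scheme \(X\) and every integer \(q\), the maps
\[
 \colim_kA_{q+k}(X_+\wedge T^k)\longrightarrow
 \colim_kH_{q+k}(X_+\wedge T^k)\longleftarrow H_q(X)
\]
are equivalences.
\end{theorem}

\begin{theorem}[Base change, answering {\cite[\S1.6.2]{EM}}]
\label{thm:base-change}
For every qcqs scheme \(S\), the map \(A_S\to\HZ_S^\mot\) is the
reflection of \(A_S\) into \(\MS_S\). For every morphism \(f:S'\to S\)
of qcqs schemes, the canonical map \(f^*\HZ_S^\mot\to\HZ_{S'}^\mot\) is
an equivalence of commutative algebras in \(\MS_{S'}\).
\end{theorem}

Both theorems are proved in Section~\ref{sec:comparison}.

\section{Square scaling and blow-up excision}\label{sec:scaling}

Call a Zariski sheaf of spectra \(E\) on \(\Sm/S\) \emph{good} if the
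following hold for every \(X\in\Sm/S\).
\begin{enumerate}
\item[(a)] The restrictions
 \(i_0^*,i_1^*:E^*(\Pp^1\times X)\to E^*(X)\) to \(0\) and \(1\) are
 equal.
\item[(b)] For every unit \(a\) on \(X\), the automorphism
 \(z\mapsto a^2z\) acts as the identity on \(E^*(\Pp^1\times X)\).
\end{enumerate}

\begin{theorem}[Excision criterion]\label{thm:criterion}
Every good sheaf satisfies elementary blow-up excision.
\end{theorem}

For fixed \(X\in\Sm/S\), the sheaf \(Y\mapsto E(X\times Y)\) on
\(\Sm/\Z\) is good. We therefore work with Zariski sheaves on
\(\Sm/\Z\) until the theorem is proved. Fix \(n\) and put
\[
 Y_1=M(L)/M(\Pp^{n-1}),\qquad Y_2=M(\A^n)/M(\{0\}),\qquad
 Q=\cofib(Y_1\to Y_2),
\]
where quotients denote cofibers. We must show that \(E^*(Q)=0\) for all
good \(E\).

Goodness is a property of the presheaf of graded groups \(E^*(-)\),
and it passes to shifts and quotients of that presheaf. If \(E\) is
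good and \(Y\) is a summand of some \(M(X)\), then \(E^Y\) is good.
This applies to \(Y_1\) and \(Y_2\), since the horizontal maps of
\eqref{eq:square} have retractions.

\subsection{The obstruction to extending across infinity}

Let \(U_0=\Pp^1-\{\infty\}\) have coordinate \(z\), and let
\(U_\infty=\Pp^1-\{0\}\) have coordinate \(w=1/z\). We write
\(z=[z:1]\). Descent for these two charts gives
\[
 K:=\fib\bigl(M(\Gm)\to M(U_\infty)\bigr)
 \simeq\fib\bigl(M(U_0)\to M(\Pp^1)\bigr).
\]
Let \(\kappa:K\to M(\Gm)\) be the canonical map. A class on
\(\Gm\times X\) extends to \(U_\infty\times X\) exactly when
\(\kappa^*\) kills it.

\begin{lemma}\label{lem:K}
If \(E\) is good, then \(E^K\) is good.
\end{lemma}

\begin{proof}
We show that \(\kappa^*:E^*(\Gm\times X)\to E^*(K\otimes M(X))\) is
surjective for all \(X\). By the long exact sequence, this is the
injectivity of \(E^*(U_\infty\times X)\to E^*(\Gm\times X)\). A class
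\(x\) in the kernel is the restriction of a class
\(\widetilde x\in E^*(\Pp^1\times X)\) that vanishes on
\(U_0\times X\). Consider the morphism
\[
 g:\Pp^1\times U_\infty\longrightarrow\Pp^1,\qquad
 ([u:v],w)\longmapsto[v-u:u+w(v-u)].
\]
At \([u:v]=[0:1]\) it is the inclusion of \(U_\infty\). At \([1:1]\) it
is constant with value \(0\). Condition (a) over \(U_\infty\times X\)
gives \(x=i_0^*g^*\widetilde x=i_1^*g^*\widetilde x=0\).
\end{proof}

Multiplication makes \(M(\Gm)\to M(\A^1)\) a map of commutative
algebras. An action of one of these monoids on a smooth scheme \(X\)
makes \(M(X)\) a module. For any \(M(\Gm)\)-module \(Y\), define
\[
 \theta_Y:K\otimes Y\xrightarrow{\ \kappa\ }M(\Gm)\otimes Y
 \longrightarrow Y.
\]
Its iterates \(\theta_Y^d:K^{\otimes d}\otimes Y\to Y\) are natural in
\(Y\) and satisfy
\(\theta_Y^{d+e}=\theta_Y^d\circ(K^{\otimes d}\otimes\theta_Y^e)\).
Call \(Y\) \emph{tame} if there is a \(d\geq1\) such that
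\(x\circ\theta_Y^d=0\) for every good \(E\) and every \(x\in E^*(Y)\).

\begin{lemma}\label{lem:tame}
Tame modules are closed under shifts, extensions, and finite colimits.
If \(X=(\Pp^1)^a\times U_\infty^b\times X_0\), where \(t\in\Gm\) acts
by \(z\mapsto t^2z\) on each of the first \(a+b\) factors and trivially
on \(X_0\), then \(M(X)\) is tame.
\end{lemma}

\begin{proof}
Closure under shifts is clear, so for the first assertion it suffices
to treat a cofiber sequence \(Y'\to Y\xrightarrow{p}Y''\) whose outer
terms are tame, with exponents \(d\) and \(e\). Let \(x\in E^*(Y)\).
The class \(x\circ\theta_Y^d\) vanishes on \(K^{\otimes d}\otimes Y'\).
It therefore equals \(x''\circ(K^{\otimes d}\otimes p)\) for some
\[
 x''\in E^*(K^{\otimes d}\otimes Y'')=(E^{K^{\otimes d}})^*(Y'').
\]
The sheaf \(E^{K^{\otimes d}}\) is good by Lemma~\ref{lem:K}. Hence
\(x''\circ(K^{\otimes d}\otimes\theta_{Y''}^e)=0\), and naturality
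gives \(x\circ\theta_Y^{d+e}=0\).

For the second assertion, write the action \(\Gm\times X\to X\) as
\(\alpha\circ s\). Here \(s\) is the automorphism of \(\Gm\times X\)
that scales the \(a\) projective coordinates by \(t^2\), and \(\alpha\)
is the action on the factors \(U_\infty\) alone. Condition (b), applied
once for each projective coordinate, shows that \(s^*\) is the identity
on \(E^*(\Gm\times X)\). The map \(\alpha\) sends each coordinate \(w\)
to \(t^{-2}w\), so it extends to \(U_\infty\times X\). Therefore
\(\kappa^*s^*\alpha^*=0\), and \(M(X)\) is tame with \(d=1\).
\end{proof}

\begin{lemma}\label{lem:injective}
Let \(Y\) be an \(M(\A^1)\)-module on which the point \(0\) acts by the
zero map. Suppose that \(E^Y\) is good for every good \(E\). Then
\(x\mapsto x\circ\theta_Y^d\) is injective on \(E^*(Y)\) for every good
\(E\) and every \(d\geq1\).
\end{lemma}

\begin{proof}
Suppose that \(x\circ\theta_Y=0\). The pullback of \(x\) along the
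action \(M(U_0)\otimes Y\to Y\) vanishes on \(K\otimes Y\). By the
second description of \(K\), it extends to a class
\(\widetilde x\in(E^Y)^*(\Pp^1)\). We have \(i_1^*\widetilde x=x\) and
\(i_0^*\widetilde x=0\). Condition (a) for \(E^Y\) gives \(x=0\). This
proves the case \(d=1\). That case applied to the good sheaf
\(E^{K^{\otimes d}}\) gives the step from \(d\) to \(d+1\).
\end{proof}

\subsection{The blow-up of the origin}

Let the monoid \(\A^1\) act on \(\A^n\) and on \(L\) by
\(v\mapsto t^2v\), and trivially on \(\Pp^{n-1}\) and \(\{0\}\). The
square \eqref{eq:square} is equivariant. Thus \(Y_1\to Y_2\to Q\) is a
cofiber sequence of \(M(\A^1)\)-modules. The endomorphism of the square
given by \(t=0\) factors through the square whose columns are both
\(\Pp^{n-1}\to\{0\}\) and whose horizontal maps are identities. Hence
\(0\) acts by the zero map on \(Y_1\), \(Y_2\), and \(Q\).

\begin{lemma}\label{lem:Q}
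The module \(Q\) is tame.
\end{lemma}

\begin{proof}
Put \(V=\A^n-\{0\}\), which is also the complement of the zero section
in \(L\). The module \(Q\) is obtained by taking cofibers from the four
modules
\[
 M(\{0\}),\qquad M(\Pp^{n-1}),\qquad M(\A^n)/M(V),\qquad M(L)/M(V).
\]
We apply Lemma~\ref{lem:tame} to each. The first two have trivial
action. Zariski excision identifies the third with
\(M((\Pp^1)^n)/M((\Pp^1)^n-\{0\})\). The scheme \((\Pp^1)^n-\{0\}\) is
covered by the \(n\) invariant opens \(z_i\ne0\). Their intersections
have the form \((\Pp^1)^a\times U_\infty^b\), so the third module is
tame.

The map \(L\to\Pp^{n-1}\) is a line bundle, and the action is by
scalars. A finite trivializing cover expresses the fourth module as a
finite colimit of modules
\[
 M(\A^1\times X_0)/M(\Gm\times X_0)\simeq
 M(\Pp^1\times X_0)/M(U_\infty\times X_0),
\]
with \(X_0\) open in \(\Pp^{n-1}\). These are tame as well.
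\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let \(d\) be an exponent for the tame module \(Q\). Let \(E\) be good,
let \(x\in E^*(Q)\), and let \(x_2\) be its image in \(E^*(Y_2)\). By
naturality, \(x_2\circ\theta_{Y_2}^d=0\). Lemma~\ref{lem:injective}
applies to \(Y_2\) and gives \(x_2=0\). Thus \(E^*(Q)\to E^*(Y_2)\) is
zero for every good \(E\).

Apply this to the sheaves \(E^{M(X)}\). The long exact sequence shows
that
\[
 (E^{Y_1})^{*-1}(X)\longrightarrow(E^Q)^*(X)
\]
is a surjection of presheaves in \(X\). Since \(E^{Y_1}\) is good, so
is \(E^Q\). Lemma~\ref{lem:injective} now applies to \(Q\) itself. The
map \(x\mapsto x\circ\theta_Q^d\) on \(E^*(Q)\) is both injective and
zero, so \(E^*(Q)=0\).
\end{proof}

\subsection{Projective bundles}

Let \((E_q)_{q\in\Z}\) be Zariski sheaves of spectra on \(\Sm/S\) with
maps \(\Pic\wedge E_{q-1}\to E_q\), where \(\Pic\) is pointed by
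\(\OO\). A line bundle \(\mathcal L\) on \(X\) then gives operators
\(c(\mathcal L):E_{q-1}\to E_q\) on the schemes over \(X\). They are
null if \(\mathcal L\) is trivial. We assume no product structure and
no commutation between these operators.

\begin{corollary}\label{cor:bundle}
Suppose that the map
\begin{equation}\label{eq:bundle}
 \sum_{j=0}^nc(\OO(1))^j\,\mathrm{pr}^*:
 \bigoplus_{j=0}^nE_{q-j}(X)\longrightarrow E_q(\Pp^n\times X)
\end{equation}
is an equivalence for \(n=1\), all \(q\), and all \(X\in\Sm/S\). Then
each \(E_q\) satisfies elementary blow-up excision, and
\eqref{eq:bundle} is an equivalence for all \(n\). The same formula
holds for the projectivization of any vector bundle of rank \(n+1\).
\end{corollary}

\begin{proof}
Every class on \(\Pp^1\times X\) has the form
\(\mathrm{pr}^*x+c(\OO(1))\mathrm{pr}^*y\). Its restrictions to \(0\)
and \(1\) both equal \(x\). A scaling fixes the class, because it
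commutes with the projection and preserves \(\OO(1)\) up to
isomorphism. Thus \(E_q\) is good and Theorem~\ref{thm:criterion}
applies.

The induction on \(n\) follows \cite[Lemma~3.3.5]{AI}. We include it
because our hypotheses are weaker, and we omit the factor \(X\) from
the notation. Let \(b:P\to\Pp^n\) be the blow-up of the origin of
\(\A^n\subset\Pp^n\). It is a \(\Pp^1\)-bundle \(r:P\to\Pp^{n-1}\), and
the exceptional divisor \(\Gamma\) is a section of \(r\). Put
\(\xi=c(b^*\OO(1))\) and \(\zeta=c(r^*\OO(1))\). Locally on
\(\Pp^{n-1}\), the bundle \(b^*\OO(1)\) is the bundle \(\OO(1)\) on a
trivial \(\Pp^1\)-bundle. By descent,
\[
 (r^*,\xi r^*):E_q(\Pp^{n-1})\oplus E_{q-1}(\Pp^{n-1})
 \xrightarrow{\ \sim\ }E_q(P).
\]
Since \(b^*\OO(1)\) is trivial on \(\Gamma\), the second summand is the
kernel of restriction to \(\Gamma\). By blow-up excision, \(b^*\)
identifies this kernel with the kernel of the split surjection
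\(E_q^*(\Pp^n)\to E_q^*(\{0\})\).

The bundles \(b^*\OO(1)\) and \(r^*\OO(1)\) are isomorphic on
\(P-\Gamma\). For any class \(y\) on \(P\), the class \((\xi-\zeta)y\)
therefore comes from a class on
\(M(P)/M(P-\Gamma)\simeq M(L)/M(L-\Gamma)\). The operator \(\xi\) kills
such classes, because \(b^*\OO(1)\) is trivial on \(L\). Hence
\(\xi\zeta=\xi^2\), and by induction \(\xi\zeta^j=\xi^{j+1}\). It
follows that \(b^*\) carries the terms \(j=1,\ldots,n\) of
\eqref{eq:bundle} to \(\xi r^*\) applied to the terms for
\(\Pp^{n-1}\). This completes the induction. The last assertion follows
by Zariski descent.
\end{proof}

In particular, in the universal property of \(K\)-theory in
\cite[Introduction]{AI}, it suffices to impose the bundle formula for
\(\Pp^1\). Take \(c(\mathcal L)=1-[\mathcal L^{-1}]\).

\section{Inversion of the projective line}\label{sec:inversion}

\begin{theorem}[Presentation of motivic spectra]\label{thm:presentation}
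Let \(S\) be a qcqs scheme and \(\tau=\Zar\) or \(\Nis\). The category
\(\Shv_\tau(\Sm/S)_*[T^{-1}]\), formed from pointed sheaves of spaces,
is stable. The canonical symmetric monoidal functor from it to
\(\MS_S^\tau\) is an equivalence.
\end{theorem}

Write \(\mathcal C=\Shv_\tau(\Sm/S)_*[T^{-1}]\). We denote a pointed
smooth \(\Z\)-scheme and the image of its base change in \(\mathcal C\)
by the same symbol. Since \(T\) is invertible, its endomorphisms in the
homotopy category form a monoid isomorphic to that of the unit. This
monoid is commutative. Hoyois uses the same observation to show that a
perfect group acts trivially on a Thom spectrum \cite[\S3]{Hoyois}. We
apply it also to rational functions of degree two.

\subsection{Stability}

\begin{lemma}\label{lem:retract}
The points \(0,1:S^0\to T\) are null in \(\mathcal C\), and \(T\) is a
retract of a suspension.
\end{lemma}

\begin{proof}
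The functions \(f(z)=z^2/(z-1)\) and \(s(z)=z+1\) define pointed
endomorphisms of \(T\) over \(\Z\). We have \(fs(0)=\infty\) and
\(sf(0)=1\). Since \(fs\) and \(sf\) are homotopic in \(\mathcal C\),
the point \(1\) is null. So is \(0=s^{-1}(1)\).

The functions \(z\mapsto z+1/(z+w)\) define a pointed map
\[
 (U_\infty)_+\wedge T\longrightarrow T,\qquad
 (w,[u:v])\longmapsto[u^2+wuv+v^2:v(u+wv)].
\]
Indeed, the first form restricts to \(u^2\) on \(v=0\) and to \(v^2\)
on \(u+wv=0\), so the two forms have no common zero. Restriction to
\(z=0\) gives the inclusion \((U_\infty)_+\to T\), which is therefore
null in \(\mathcal C\). Consider the fiber sequence of mapping spaces
\[
 \Map((U_\infty,\infty),T)\longrightarrow\Map((U_\infty)_+,T)
 \longrightarrow\Map(S^0,T).
\]
Its second map has a pointed section, so it is surjective on \(\pi_1\).
The first map thus has trivial kernel on \(\pi_0\). Hence the pointed
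inclusion \((U_\infty,\infty)\to T\) is null. By translation, so is
\((\Pp^1-\{1\},\infty)\to T\).

These two opens cover \(\Pp^1\). Descent gives a cofiber sequence
\[
 (\Pp^1-\{0\})\vee(\Pp^1-\{1\})\longrightarrow T\longrightarrow
 \Sigma(\Pp^1-\{0,1\}),
\]
with all terms pointed at infinity. The first map is null, so the
identity of \(T\) extends over the cofiber.
\end{proof}

After a permutation of \(0,1,\infty\), the last step gives a retraction
of the canonical map \(T\to\Sigma\Gm\). So every object of
\(\mathcal C\) is fundamental in the sense of \cite{AI}. The next
lemma is a variant of \cite[Theorem~2.4.5]{AI}, with a direct proof.

\begin{lemma}\label{lem:stable}
A pointed presentably symmetric monoidal \(\infty\)-category whose unit
is a retract of a suspension is stable.
\end{lemma}

\begin{proof}
Work in the homotopy category. Choose \(i:\one\to X\otimes S^1\) and
\(r:X\otimes S^1\to\one\) with \(ri=\mathrm{id}\). For
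\(g:S^1\otimes Y\to S^1\otimes Z\), put
\[
 g^\flat=(r\otimes Z)(X\otimes g)(i\otimes Y):Y\longrightarrow Z.
\]
Then \((S^1\otimes f)^\flat=f\) for every \(f:Y\to Z\).

The symmetry of \(S^1\otimes S^1\) is \(\epsilon\otimes S^1\), where
\(\epsilon\) is a reflection. Conjugation by the symmetry therefore
fixes \(S^1\otimes g\). This says that the two maps
\(S^1\otimes S^1\otimes Y\to S^1\otimes S^1\otimes Z\) obtained by
letting \(g\) act through either circle are equal. In the formula for
\(S^1\otimes g^\flat\), we may thus let \(g\) act through the outer
circle. The maps \(i\) and \(r\) then cancel, and
\(S^1\otimes g^\flat=g\).

Suspension is therefore fully faithful on the homotopy category, so the
unit \(Y\to\Omega\Sigma Y\) is an equivalence. The counit
\(\Sigma\Omega Z\to Z\) is then an equivalence for suspensions and for
their retracts. Every \(Z\) is a retract of \(\Sigma(X\otimes Z)\).
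Hence suspension is an equivalence, which implies stability
\cite[Corollary~1.4.2.27]{HA}.
\end{proof}

\subsection{Excision}

\begin{proof}[Proof of Theorem~\ref{thm:presentation}]
Tensor the retraction of Lemma~\ref{lem:retract} with \(T^{-1}\).
Lemma~\ref{lem:stable} shows that \(\mathcal C\) is stable. In this
proof \(M(X)\) is the image of \(X_+\) in \(\mathcal C\). We show that
for each \(E\in\mathcal C\) the sheaf of mapping spectra
\(X\mapsto E(M(X))\) is good.

The augmentation and the projection to \(T\) give
\(M(\Pp^1)\simeq\one\oplus T\). By Lemma~\ref{lem:retract}, the points
\(0\) and \(1\) have the same two components. This gives (a).

For (b), identify \(T\) with the fiber of the augmentation. An
automorphism \(g\) of \(\Pp^1_X\) over \(X\) gives a map
\(m_g:M(X)\otimes M(\Pp^1)\to M(\Pp^1)\) compatible with augmentations.
It restricts to a map \(M(X)\otimes T\to T\). As \(T\) is invertible,
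this restriction is \(\chi(g)\otimes T\) for a unique class
\(\chi(g):M(X)\to\one\). These classes form a commutative ring, with
product defined by the diagonal of \(X\), and
\(\chi(gg')=\chi(g)\chi(g')\). Thus \(\chi\) is trivial on commutators.

The automorphism \(g(z)=a^2z\) is the commutator of \(z\mapsto az\) and
\(z\mapsto1/z\), and it fixes infinity. Therefore \(m_g\) agrees with
\(m_{\mathrm{id}}\) on both summands of \(M(X)\otimes M(\Pp^1)\). The
endomorphism of \(M(\Pp^1_X)\) induced by \(g\) is obtained from
\(M(X)\otimes m_g\) by composing with the diagonal of \(X\). It is
therefore the identity, which gives (b).

By Theorem~\ref{thm:criterion}, all elementary blow-up squares are
pushouts in \(\mathcal C\). The category \(\MS_S^\tau\) is initial
among the presentably symmetric monoidal categories under
\(\Shv_\tau(\Sm/S)_*\) that are stable, make these squares pushouts,
and make \(T\) invertible. The category \(\mathcal C\) is initial for
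the last condition and satisfies the other two. The two categories are
therefore equivalent.
\end{proof}

\begin{remark}[The role of the topology]
With Nisnevich descent, elementary blow-up excision implies excision
for all smooth centers \cite[Proposition~2.2]{AHI}. Zariski descent is
not enough for this. For \(X\in\Sm/\Q\), let \(\rho(X)\) be the closure
of \(X(\Q)\) in \(X(\mathbb R)\). This functor preserves finite
products, open covers, and intersections of opens, and
\(\rho(\Pp^1)=S^1\). It thus induces an exact functor from
\(\MS^\Zar_\Q\) to spectra. Blow up \(\A^2\) along
\(\{x^2=2,\ y=0\}\). The center and the exceptional divisor have no
rational points. The blow-up is sent to the real plane blown up at two
points, which has nonzero first homology. So this blow-up square is not
a pushout in \(\MS^\Zar_\Q\).
\end{remark}

\section{Cdh descent for telescopes of rigid modules}\label{sec:rigid}

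In this section all schemes are of finite type over \(\Z\). For such a
scheme \(B\), let \(\Sch/B\) be the Nisnevich site of \(B\)-schemes of
finite type. Sheaves are evaluated on henselian local rings and residue
fields by passing to colimits. A sheaf of spectra \(F\) on \(\Sch/\Z\)
is \emph{rigid} if \(F(\OO^h_{Y,y})\to F(k(y))\) is an equivalence for
every \(Y\) and every \(y\in Y\). A graded module is rigid if each of
its components is rigid.

\begin{theorem}\label{thm:rigid}
If \(C\) is a rigid graded \(A\)-module on \(\Sch/\Z\), then \(\Tel C\)
satisfies the projective bundle formula and cdh descent.
\end{theorem}

Fix such a module \(C\) and put \(E=\Tel C\). For a sheaf \(F\) on
\(\Sch/B\) and a \(B\)-scheme \(W\), write \(F^W(Y)=F(Y\times_BW)\).

\subsection{Classes with support}

\begin{lemma}\label{lem:support}
Let \(N\) be either \(C\) or \(E\), and let \(B\) be a scheme.
\begin{enumerate}
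\item If the closed subschemes \(Z_1,Z_2\) cover the underlying space
 of \(B\), then
 \[
  N(B)\simeq N(Z_1)\times_{N(Z_1\cap Z_2)}N(Z_2).
 \]
\item Let \(Z\subset B\) be a closed subscheme, and let
 \(u\in\pi_0A_n(B)\) vanish on \(B-Z\). There is a map
 \(\gamma:N^Z\to N\langle n\rangle\) of graded sheaves on \(\Sch/B\)
 whose composite with the restriction \(N\to N^Z\) is multiplication by
 \(u\) on homotopy groups.
\end{enumerate}
\end{lemma}

\begin{proof}
First take \(N=C\). Let \(y\) be a point of a \(B\)-scheme \(Y\). If
\(y\) does not lie over \(Z\), the stalk of \(C^Z\) at \(y\) is zero.
If it does, the stalk is \(C(\OO^h_{Y\times_BZ,y})\), and \(C\to C^Z\)
is an equivalence at \(y\) by rigidity. The square of sheaves
\(C,C^{Z_1},C^{Z_2},C^{Z_1\cap Z_2}\) is therefore cartesian at every
stalk. This proves (1).

For (2), let \(\one_Z=M(B)/M(B-Z)\), as a sheaf on \(\Sch/B\). Its
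stalk at \(y\) is the sphere spectrum if \(y\) lies over \(Z\), and
zero otherwise. Stalks commute with tensor products. The two maps of
\(A\)-modules
\[
 \one_Z\otimes C\longrightarrow\one_Z\otimes C^Z\longleftarrow C^Z
\]
are thus equivalences, and they are compatible with the maps from
\(C\). The hypothesis on \(u\) says that it factors through a map
\(\one_Z\to A_n\). Multiplication by this map gives an \(A\)-linear map
\(\gamma:C^Z\simeq\one_Z\otimes C\to C\langle n\rangle\) with the
required property.

Now take \(N=E\). Property (1) is stable under product with \(\Pp^1\),
so it passes to the telescope. The telescope is also defined for
\(A\)-modules on \(\Sch/B\), and it commutes with \((-)^Z\). The map
\(\Tel\gamma\) then proves (2).
\end{proof}

\subsection{The diagonal of the projective line}

The next two proofs use classes supported on a diagonal or a graph, in
the spirit of Beilinson's resolution \cite{Beilinson}.

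\begin{proposition}\label{prop:bundle}
The module \(E\) satisfies the projective bundle formula.
\end{proposition}

\begin{proof}
Let \(h_1,h_2\) be the two pullbacks of \(h\) to \(\Pp^1\times\Pp^1\).
By (M2), their sum is the first Chern class of the diagonal divisor. It
thus vanishes off the diagonal. Let \(y\in\pi_*C_q(Y_+\wedge T)\), and
let \(y_1,y_2\) be its two pullbacks to \(Y\times\Pp^1\times\Pp^1\).
Their difference vanishes on the diagonal. Lemma~\ref{lem:support}(2)
gives
\[
 (h_1+h_2)(y_1-y_2)=0.
\]
Setting the second coordinate to infinity gives \(hy=0\) on
\(Y\times\Pp^1\). Hence \(h_1y_1=h_2y_2=0\), and the relation becomes
\begin{equation}\label{eq:swap}
 h_2y_1=h_1y_2.
\end{equation}

Fix \(X\) and \(q\), and put \(V_k=\pi_*C_{q+k}(X_+\wedge T^k)\). For
\(x\in V_k\) and \(1\leq i\leq k+1\), define \(x^{(i)}\in V_{k+1}\) as
follows. Pull \(x\) back along the projection that omits the \(i\)-th
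coordinate, and multiply by \(h\) in that coordinate. Equation
\eqref{eq:swap} for the coordinates \(i,i+1\) says that
\(x^{(i)}=x^{(i+1)}\). Thus \(x^{(1)}=x^{(k+1)}\).

The transition map \(V_k\to V_{k+1}\) is \(x\mapsto x^{(k+1)}\), and
\[
 \pi_*E_q(X)=\colim_kV_k,\qquad
 \pi_*E_{q+1}(X_+\wedge T)=\colim_kV_{k+1}.
\]
Multiplication by \(h\) from the first group to the second is induced
by \(x\mapsto x^{(1)}\). This equals the transition map, so it is an
isomorphism. Hence \(E\) satisfies the \(\Pp^1\)-bundle formula. Now
apply Corollary~\ref{cor:bundle} to the restriction of \(E\) to
\(\Sm/X\), with \(c(\mathcal L)\) given by multiplication by
\(c_1(\mathcal L)\).
\end{proof}

\subsection{Proper modifications}

\begin{lemma}\label{lem:split}
Let \(f_0,\ldots,f_n\) be functions on a scheme \(Y\), with \(n\geq1\).
Let \(W\subset\Pp^n_Y\) be defined by the equations \(f_ix_j=f_jx_i\).
For every \(q\), the pullback map \(E_q\to E_q^W\) of sheaves on
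\(\Sch/Y\) has a retraction.
\end{lemma}

\begin{proof}
Put \(\xi=c_1(\OO(1))\in\pi_0A_1(\Pp^n_Y)\). We claim that \(\xi^n\)
vanishes on the complement of \(W\). By pullback it suffices to treat
\(Y=\A^{n+1}_\Z\) with its coordinate functions. The complement is then
smooth over \(\Z\), so we may compute in \(H\). The scheme \(W\) is the
zero scheme of the section \((f_0,\ldots,f_n)\) of the rank \(n\)
bundle \(\OO^{n+1}/\OO(-1)\). By the Whitney formula, the top Chern
class of this bundle is \(\xi^n\). Off \(W\) the bundle has a trivial
line subbundle, so this class vanishes there.

Apply Lemma~\ref{lem:support}(2) with \(B=\Pp^n_Y\), \(Z=W\), and
\(u=\xi^n\). For \(Y'\in\Sch/Y\) we obtain natural maps
\[
 E_q(Y'\times_YW)\xrightarrow{\ \gamma\ }E_{q+n}(\Pp^n_{Y'})
 \longrightarrow E_q(Y').
\]
The second map takes the coefficient of \(\xi^n\) in the decomposition
of Proposition~\ref{prop:bundle}. A class \(x\) pulled back from \(Y'\)
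is sent to \(\xi^nx\) and then to \(x\). The composite
\(E_q\to E_q^W\to E_q\) is therefore an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
It remains to prove excision for abstract blow-up squares. Fix \(q\), a
scheme \(X\), and a closed subscheme \(Z\) with open complement \(U\).
Define a sheaf on \(\Sch/X\) by
\[
 F(Y)=\fib\bigl(E_q(Y)\to E_q(Y\times_XZ)\bigr).
\]
Call a morphism of \(X\)-schemes a \emph{modification} if it is proper
and is an isomorphism over \(U\). We show that \(F\) inverts every
modification. For a modification \(Y'\to Y\) that is a closed
immersion, this is Lemma~\ref{lem:support}(1) for the closed subschemes
\(Y'\) and \(Y\times_XZ\).

\smallskip
\noindent\emph{Blow-ups.}
Consider the blow-up of \(Y\) in an ideal that is the unit ideal over
\(U\). By Zariski descent we may assume that the ideal is generated by
functions \(f_0,\ldots,f_n\), with \(n\geq1\). Let \(W\) be as in
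Lemma~\ref{lem:split}. The blow-up is a closed subscheme of \(W\), and
both are isomorphic to \(Y\) over \(U\). It therefore suffices to show
that \(F(Y)\to F(W)\) is an equivalence.

The retraction in Lemma~\ref{lem:split} is natural for
\(Y'\times_XZ\to Y'\). It gives a decomposition \(F^W\simeq F\oplus F'\)
of sheaves on \(\Sch/Y\), in which the inclusion of \(F\) is the
pullback map. The diagonal \(W\to W\times_YW\) is a closed immersion
and a modification. Both projections thus induce equivalences
\[
 F(W)\longrightarrow F(W\times_YW).
\]
One of these is the map \(F\to F^W\) evaluated at \(W\), so
\(F'(W)=0\). The other is the restriction \(F^W(Y)\to F^W(W)\), so its
summand \(F'(Y)\to F'(W)\) is an equivalence. Hence \(F'(Y)=0\), as
required.

\smallskip
\noindent\emph{General modifications.}
Let \(Y_1\to Y_0\) be a modification. There is a morphism
\(Y_2\to Y_1\) such that \(Y_2\to Y_0\) is a blow-up of the kind just
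treated \cite[Tag~081T]{Stacks}. The morphism \(Y_2\to Y_1\) is again a
modification. So there is also a morphism \(Y_3\to Y_2\) such that
\(Y_3\to Y_1\) is such a blow-up. In the sequence
\[
 F(Y_0)\longrightarrow F(Y_1)\longrightarrow F(Y_2)\longrightarrow F(Y_3),
\]
both composites of two consecutive maps are equivalences. All three
maps are therefore equivalences. The case \(Y_0=X\) is excision for
abstract blow-ups with center \(Z\). Since \(E_q\) is a Nisnevich
sheaf, it is a cdh sheaf.
\end{proof}

\section{Comparison with motivic cohomology}\label{sec:comparison}

Let \(D=\cofib(A\to H)\), a graded \(A\)-module.

\subsection{Finite and rational coefficients}

The next two propositions concern sheaves on \(\Sch/\Z\).

\begin{proposition}\label{prop:finite}
For every prime \(p\), one has \(\Tel(D/p)=0\).
\end{proposition}

\begin{proof}
By (M3) there is a cofiber sequence of graded \(A\)-modules
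\[
 D/p\longrightarrow C\longrightarrow G,\qquad
 C=\cofib(A\to H^\TC)/p,\qquad G=\cofib(H\to H^\TC)/p.
\]
We claim that \(C\) is rigid. It is zero in negative weights. Let
\(q\geq0\) and let \(R\) be a henselian local ring. By (M4) and (M5),
the map \(\F_p(q)^\lis(R)\to\F_p(q)^\syn(R)\) identifies its source
with the truncation \(\tau^{\leq q}\) of its target. Composing with the
map to \(\F_p(q)^\BMS(R)\) gives a cofiber sequence
\[
 \tau^{>q}\F_p(q)^\syn(R)\longrightarrow C_q(R)[-2q]\longrightarrow
 \RG_\et(R,j_!\mu_p^{\otimes q})[1],
\]
natural in \(R\). By (M5), the outer terms are unchanged on passing to
the residue field. This proves the claim.

By Theorem~\ref{thm:rigid}, \(\Tel C\) is a cdh sheaf. The module \(G\)
is a cdh sheaf by (M3), and hence so is \(\Tel G\). Therefore
\(\Tel(D/p)\) is a cdh sheaf. The cdh sheafification of \(D/p\) is zero
by (M3). The map \(D/p\to\Tel(D/p)\) is thus null in each weight, and
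\eqref{eq:nilpotent} gives the result.
\end{proof}

The rational case is the usual argument for Bass delooping.

\begin{proposition}\label{prop:rational}
One has \(\Tel(D_\Q)=0\).
\end{proposition}

\begin{proof}
By (M4), the stalks of \((D_\Q)_q\) are
\((\tau^{>2q}\Q(q)^\mot(R))[2q]\). Their homotopy groups vanish in
nonnegative degrees. Hence \(\pi_j(D_\Q)_q(X)=0\) for all \(j\geq0\),
all \(q\), and all \(X\).

The class \(h\) vanishes on both charts of \(\Pp^1\). It is therefore
the pullback of a class \(v\in\pi_1A_1(\Gm)\) along the
Mayer--Vietoris map \(\partial:M(\Pp^1)\to\Sigma M(\Gm)\). Let
\(x\in\pi_j(D_\Q)_q(X)\). Up to sign, \(x\times h^{\times m}\) is the
pullback along \(\partial^{\otimes m}\) of
\[
 x\times v^{\times m}\in\pi_{j+m}(D_\Q)_{q+m}(X\times\Gm^m).
\]
This group is zero once \(j+m\geq0\). Apply \eqref{eq:nilpotent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delooping}]
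The second map is an equivalence by (M2). The cofiber of the first is
\((\Tel D)_q(X)\). For \(X\) of finite type over \(\Z\), every prime
acts invertibly on this spectrum by Proposition~\ref{prop:finite}. Its
rationalization vanishes by Proposition~\ref{prop:rational}, so it is
zero. The presheaf \((\Tel D)_q\) is finitary, because \(A\) and \(H\)
are. Every qcqs scheme is a limit of schemes of finite type over \(\Z\)
along affine maps \cite[Theorem~C.9]{TT}. Hence \(\Tel D\) vanishes on
all qcqs schemes.
\end{proof}

\subsection{Base change and realizations}

A telescope need not compute the reflection of a symmetric spectrum.
We use only that a symmetric spectrum with zero telescope has zero
reflection. The argument is that of \cite[Theorem~3.1.11]{HSS}.

\begin{proof}[Proof of Theorem~\ref{thm:base-change}]
For a lax \(T\)-spectrum \(N\) over \(S\), put
\[
 R^\infty N=\colim\bigl(N\xrightarrow{\sigma}RN
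 \xrightarrow{R\sigma}R^2N\longrightarrow\cdots\bigr).
\]
The map \(N\to R^\infty N\) is natural, and it is an equivalence for
\(N\in\MS_S\). For \(N=D_S\), each transition map acts on homotopy
groups as the exterior product with \(h\) in a new coordinate.
Theorem~\ref{thm:delooping} and \eqref{eq:nilpotent} therefore give
\(R^\infty D_S=0\). By naturality, every map from a shift of \(D_S\) to
an object of \(\MS_S\) is null. Since \(H_S\) lies in \(\MS_S\), the
map \(A_S\to H_S\) is the reflection of \(A_S\).

Let \(g:S\to\Spec\Z\) be the structure map. The presheaf pullback of
\(H_q|_{\Sm/\Z}\) sends \(Y\in\Sm/S\) to the colimit of \(H_q(V)\) over
the maps \(Y\to V\) with \(V\in\Sm/\Z\). This is the left Kan extension
used to define \(A_q\). Nisnevich sheafification commutes with
restriction to \(\Sm/S\). The levelwise pullback of \(\HZ^\mot_\Z\) is
thus \(A_S\), and the first paragraph shows that
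\[
 g^*\HZ^\mot_\Z\longrightarrow\HZ^\mot_S
\]
is an equivalence.

For \(f:S'\to S\), consider the maps
\(f^*g^*\HZ^\mot_\Z\to f^*\HZ^\mot_S\to\HZ^\mot_{S'}\). The first map
and the composite are equivalences. So the second is an equivalence. It
is a map of commutative algebras by construction.
\end{proof}

Applied to \(S\to\Spec k\) for a prime field \(k\), the theorem gives
the equicharacteristic form of the comparison in \cite[\S1.6.2]{EM}.
It also follows that realization maps defined on smooth schemes extend
to singular schemes.

\begin{corollary}[Extension of realizations]
Let \(N\) be a graded commutative algebra in Nisnevich sheaves of
spectra on \(\Sch/\Z\). Let \(\varphi:H|_{\Sm/\Z}\to N|_{\Sm/\Z}\) be a
map of graded commutative algebras, and suppose that \(N\) satisfies
the \(\Pp^1\)-bundle formula for the class \(\varphi(h)\). Then the
space of extensions of \(\varphi\) to an algebra map \(H\to N\) is
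contractible.
\end{corollary}

\begin{proof}
By adjunction, \(\varphi\) makes \(N\) an \(A\)-algebra, and the
extensions are the \(A\)-algebra maps \(H\to N\). The graded
\(A\)-modules satisfying the \(\Pp^1\)-bundle formula form a reflective
subcategory. If a module lies in it, so does every internal mapping
object with that target. The reflection is therefore symmetric
monoidal. Any map from a shift of \(D\) to a module in the subcategory
factors through a shift of \(\Tel D=0\). Hence \(H\) is the reflection
of \(A\). It is thus the unit of the subcategory, and its initial
commutative algebra.
\end{proof}

\begin{remark}[Extent of the results]
The proofs use neither resolution of singularities nor pro-cdh descent.
The theorems on motivic cohomology are proved for classical schemes,
and we make no claim for derived schemes. We also do not identify
\(\HZ^\mot_S\) with a slice of the sphere or of \(K\)-theory in
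\(\MS_S\).
\end{remark}

\end{document}
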